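\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\RH}{\mathbb{R}\mathcal{H}}
\newcommand{\CH}{\mathbb{C}\mathcal{H}}
\newcommand{\HH}{\mathbb{H}\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{corintro}[theointro]{Corollary}
\newtheorem{propintro}[theointro]{Proposition}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

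\title{Global uniqueness of Einstein fillings in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in high dimensions, an asymptotically real, complex or
quaternionic hyperbolic Einstein manifold with controlled geometry and a large
spectral gap is the only Einstein filling of its conformal infinity. Nothing is
assumed on the topology or the curvature of the competing filling. This gives
the Einstein rigidity of the complex and quaternionic hyperbolic spaces of large
dimension, of their Einstein deformations, and of the manifolds obtained from the
complex ones by the $1$-handle surgery of Biquard and Rollin.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about uniqueness in the Dirichlet problem at infinity for Einstein
metrics. Many \emph{asymptotically complex hyperbolic} (ACH) Einstein metrics are
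known, from the work of Cheng and Yau \cite{CY}, the deformation theory of
Biquard \cite{Biq00} and the wormhole construction of Biquard and Rollin
\cite{BR}. These methods give uniqueness among K\"ahler metrics, or among nearby
metrics on the same manifold. We show that in high dimensions a large class of
them is unique among all Einstein metrics on all manifolds.

\subsection{Statement of results}
Let $X$ be the interior of a compact manifold of dimension $m=2n$, with boundary
$Y$ and defining function $u$. Let $\eta$ be a contact form on $Y$, and $J$ a
complex structure on $\ker\eta$, not necessarily integrable, for which
$\gamma=d\eta(\cdot,J\cdot)$ is a metric. Put $w=\sqrt u$. A metric $g$ on $X$ is
ACH with \emph{conformal infinity} $(Y,J)$ if, in a collar of $Y$,
$$ g=\frac{du^2+\eta^2}{4u^2}+\frac{\gamma}{4u}+O(w^\delta) $$
for some $\delta>0$, with the same decay for all covariant derivatives of the
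error. The model is $\CH^n$, with sectional curvatures in $[-4,-1]$; our metrics
are those of \cite{BR} divided by $4$.

Replacing the model by $\RH^m$ or $\HH^{m/4}$, and $J$ by a conformal or a
quaternionic contact structure, one obtains the real and quaternionic versions
\cite{Biq00}. We call all these metrics \emph{asymptotically symmetric}. In each
case $-\log w$ differs from the distance to a point by a bounded function. If $g$
and $g_0$ have the same conformal infinity, their collars can be identified so
that $g-g_0=O(w^\delta)$ with all derivatives. An \emph{Einstein filling} of a
structure on $Y$ is a connected asymptotically symmetric Einstein manifold with
this conformal infinity.

Let $K\geq1$. We say that a complete $m$-dimensional manifold is
\emph{$K$-tame} if its sectional curvatures, its injectivity radius and the bottom
$\lambda_0$ of the spectrum of its Laplacian satisfy
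\begin{equation}\label{eq:tame}
 |\sec|\leq K,\qquad \inj\geq \frac1K,\qquad \lambda_0\geq\frac{m^2}K .
\end{equation}
For example $\CH^n$ and $\HH^n$ have $\lambda_0\geq m^2/4$, so they are $4$-tame
in every dimension.

\begin{theointro}\label{theo:main}
For every $K\geq1$ there is an integer $m_0(K)$ with the following property. Let
$(M,g_0)$ be a connected, $K$-tame, asymptotically symmetric Einstein manifold of
dimension $m\geq m_0(K)$. Then every Einstein filling $(X,g)$ of the conformal
infinity of $M$ is isometric to $(M,g_0)$, by an isometry inducing the identity at
infinity.

The conclusion still holds if the conformal infinity of $M$ is only assumed to be
a union of components of that of $X$.
\end{theointro}

The hypothesis \eqref{eq:tame} bears on $M$ alone. The manifold $X$ need not be
K\"ahler, spin or diffeomorphic to $M$, and no bound on its curvature enters
$m_0$. The manifold $M$ need not be simply connected or negatively curved.
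Theorem~\ref{theo:tech} below is a more general version, which does not refer to
a conformal infinity.

\begin{corintro}\label{cor:rigid}
For all large $n$, the space $\CH^n$ is the only Einstein filling of the standard
CR sphere $S^{2n-1}$, and $\HH^n$ is the only Einstein filling of the standard
quaternionic contact sphere $S^{4n-1}$.
\end{corintro}

\begin{rmk}
The bound on the injectivity radius cannot be dropped. The quotient of $\RH^m$ by
a very short translation satisfies the two other conditions, and has the same
conformal infinity as two AdS-Schwarzschild metrics on $\RR^2\times S^{m-2}$
\cite{HP}. The proof uses the size of $m$ in an essential way. We do not compute
$m_0$, and we do not settle Corollary~\ref{cor:rigid} in low dimensions.
\end{rmk}

The closest earlier results are the following. In the real case, the rigidity of
$\RH^m$ is known in all dimensions \cite{AD,Qing,DJ,LQS}, and global uniqueness
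has been proved near the round sphere \cite{CGJQ} and near suitable cylinders
$S^1\times S^{m-2}$ \cite{CYZ}. These results rest on the positive mass theorem,
or on the Yamabe and Bishop-Gromov inequalities, whose equality case is the real
hyperbolic space. In the complex case, rigidity theorems for $\CH^n$ were obtained
by spinorial methods for K\"ahler metrics \cite{Her,BoH,MM}, and for almost
Hermitian metrics under additional conditions \cite{Lis}. Rollin \cite{Rol} used
Seiberg-Witten theory to prove the rigidity of $\CH^2$ among Einstein metrics on
the $4$-ball. Finally, the unique continuation theorems of \cite{AH,Biq08,BH}
require the Neumann data at infinity as well as the Dirichlet data.
Theorem~\ref{theo:main} uses the Dirichlet data only.

\subsection{Applications}
In the following examples $K$ is fixed and $m$ is large in terms of $K$.
\begin{enumerate}
\item \emph{Negatively curved metrics}: a simply connected manifold with
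$-K\leq\sec\leq-1/K$ is $16K$-tame, by McKean's inequality \cite{McK}. With $K=5$
this covers the Einstein deformations of $\CH^n$ and $\HH^n$ built in
\cite{Biq00}. Hence, for large $n$, \emph{every $J$ close enough to the standard CR
structure of $S^{2n-1}$ has exactly one Einstein filling}.
\item \emph{K\"ahler-Einstein metrics}: if the Cheng-Yau metric of a strictly
pseudoconvex domain is $K$-tame, then every Einstein filling of the boundary is
that metric, and in particular is K\"ahler.
\item \emph{Complex hyperbolic quotients}: let $\Gamma\backslash\CH^n$ be an ACH
manifold with $\inj\geq1/K$, the critical exponent of $\Gamma$ being at most
$(2-1/K)n$. Corlette's formula for $\lambda_0$ \cite{Cor} shows that it is
$4K$-tame. It is therefore the only Einstein filling of its spherical CR boundary.
\end{enumerate}

More topology comes from the gluing theorem of \cite{BR}, because tameness
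survives the addition of wormholes.

\begin{propintro}\label{prop:worm}
Let $K\geq4$ and let $m$ be large in terms of $K$. Let $M$ be an ACH Einstein
manifold of dimension $m$ whose components are $K$-tame, and let $M^\sharp$ be a
connected manifold obtained from $M$ by adding $1$-handles as in \cite{BR}. Then
$M$ is unobstructed, and for small gluing parameters the Biquard-Rollin metric on
$M^\sharp$ is $2K$-tame. It is thus the only Einstein filling of its conformal
infinity.
\end{propintro}

The proof of Theorem~\ref{theo:main} pushes an almost isometric map from the end
of $X$ into its interior. On a tame manifold, heat drifts to infinity at a speed
of order $m$, while the norm of the curvature tensor is $O(m^{3/2})$. At time
$m^{-7/4}$ the curvature has had almost no effect, but the drift $m^{-3/4}$ is
much larger than the fluctuation $m^{-7/8}$ of a Lipschitz function. So the heat
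kernel of $X$, based at a point slightly beyond the known region, is concentrated
in the known region. We can then compute its entropy, and deduce a curvature bound
at the base point, in the spirit of Perelman's pseudolocality theorem \cite{Per}.
With this bound, the harmonic map flow enlarges the known region and reduces the
error.

Section~\ref{sec:heat} contains the heat kernel estimates.
Section~\ref{sec:approx} bounds the curvature of $X$ beyond the known region. The
iteration is carried out in Section~\ref{sec:prop}, which ends with the proofs of
the results above.

\section{Geometry of the heat kernel}\label{sec:heat}
In this section $(X,g)$ is complete of dimension $m$, with $\Ric=-\Lambda g$ and
$\Lambda>0$. We assume \emph{bounded geometry}, that is, bounded curvature and
positive injectivity radius. This is used only qualitatively: the constants
$c,C>0$ of this section are absolute.

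\subsection{Conventions}
We write $\Delta=\tr\nabla^2$ and $\Box=\partial_s-\Delta$. The symbol $|\cdot|$
denotes the Hilbert-Schmidt norm, and $\|\cdot\|$ the operator norm. In a product
$S*S'$, indices are contracted only between the two factors, so that
$|S*S'|\leq C|S||S'|$ in every dimension. Since $g$ is Einstein, $\Rm$ is
divergence free and $\Lambda\leq|\Rm|$. For a tensor $\Theta$ of bounded rank and
a solution of $\Box u=0$, one has
\begin{equation}\label{eq:comm}
\begin{gathered}
 [\Delta,\nabla]\Theta=\Rm*\nabla\Theta-\Lambda\nabla\Theta,\qquad
 \Delta\Rm=\Rm*\Rm-2\Lambda\Rm,\\
 \Box\nabla^2u=\Rm*\nabla^2u+2\Lambda\nabla^2u .
\end{gathered}
\end{equation}
We fix a smooth nondecreasing function $\zeta$, equal to $0$ on $(-\infty,1/3]$
and to $1$ on $[1,\infty)$.

Let $P_s$ be the heat semigroup, $p_s$ its kernel, and
$\nu_{x,s}=p_s(x,\cdot)\vol$. The kernel has two-sided Gaussian bounds, and the
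derivatives of $\log p_s$ grow polynomially in the distance, locally uniformly in
$s>0$. This justifies the integrations by parts below. The maximum principle holds
in the following form: if $G$ and $G'$ are bounded and $\Box G\leq G'$, then
$G_\sigma\leq P_\sigma G_0+\int_0^\sigma P_{\sigma-s}G'_s\,ds$. Put
$$ \beta(s)=\frac{\Lambda}{1-e^{-2\Lambda s}}\geq\frac1{2s},\qquad
 \text{so that}\quad \beta'=-2\beta(\beta-\Lambda). $$
The Bakry-\'Emery gradient bound and the Poincar\'e inequality for the heat kernel
\cite{BGL} read
\begin{equation}\label{eq:BE}
 |\nabla P_su|\leq e^{\Lambda s}P_s|\nabla u|,\qquad
 (\beta(s)-\Lambda)\Var_{\nu_{x,s}}(u)\leq\int|\nabla u|^2d\nu_{x,s}.
\end{equation}
If $\Lambda s\leq1/2$ and $u$ is $1$-Lipschitz, then
\begin{equation}\label{eq:conc}
 \nu_{x,s}\big(|u-P_su(x)|\geq a\big)\leq2e^{-a^2/8s},\qquad
 \int d(x,\cdot)^2d\nu_{x,s}\leq4ms .
\end{equation}
The first inequality is Gaussian concentration \cite[Chapter 5]{BGL}. The second
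follows from the comparison $\Delta d^2\leq2m+\Lambda d^2$.

\subsection{A gradient estimate}
We localize on superlevel sets of a subharmonic function. Unlike balls, they cost
no power of the dimension. Let $t$ be a smooth function on $X$ with
\begin{equation}\label{eq:t}
 |\nabla t|\leq1,\qquad\Delta t\geq0 .
\end{equation}
Any cutoff $\omega=\zeta(t-a)$ then satisfies $|\nabla\omega|\leq C$ and
$\Delta\omega\geq-C$.

\begin{lemma}\label{lem:bern}
Let $\Theta_s$, $0\leq s\leq\sigma\leq1$, be tensor fields, bounded together with
their gradients. Suppose that on $U=\{t>a\}$ one has $|\Box\Theta|\leq C|\Theta|$
and $|\Box\nabla\Theta|\leq C(|\Theta|+|\nabla\Theta|)$. Then on $\{t\geq a+1\}$,
$$ \sigma^2|\nabla\Theta_\sigma|^2\leq
 C'\int_0^\sigma P_{\sigma-s}\big(1_U|\Theta_s|^2\big)ds, $$
where $C'$ depends only on $C$.
\end{lemma}
\begin{proof}
Let $\omega=\zeta(t-a)$. Absorbing the cross terms, we get
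\begin{align*}
 \Box(\omega^2|\Theta|^2)&\leq-\omega^2|\nabla\Theta|^2+C1_U|\Theta|^2,\\
 \Box(\omega^4|\nabla\Theta|^2)&\leq C\omega^2(|\nabla\Theta|^2+|\Theta|^2).
\end{align*}
For a large constant $C_1$, the function
$G=s^2\omega^4|\nabla\Theta|^2+C_1s\,\omega^2|\Theta|^2$ thus satisfies
$\Box G\leq C'1_U|\Theta|^2$, and $G_0=0$.
\end{proof}

\subsection{Entropy}
Write $p_s(x,\cdot)=e^{-f}$ and $\xi=\nabla_x\log p_s(x,\cdot)$. The function
$\xi$ has values in $T_xX$ and mean zero. Define
$$ S=\int f\,d\nu_{x,s},\qquad \mathcal J=\int|\nabla f|^2d\nu_{x,s},\qquad
 I=\int\xi\otimes\xi\,d\nu_{x,s}. $$
Differentiating gives $\partial_sS=\mathcal J$ and $\Box S=\tr I$. Since
$\int\Delta f\,d\nu_{x,s}=\mathcal J$, Bochner's formula gives
$$ \partial_s\mathcal J=-2\int\big(|\nabla^2f|^2-\Lambda|\nabla f|^2\big)d\nu_{x,s}
 \leq-\tfrac2m\mathcal J^2+2\Lambda\mathcal J . $$
The function $m\beta$ solves the corresponding equation and is infinite at $s=0$.
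Hence
\begin{equation}\label{eq:fisher}
 \mathcal J\leq m\beta .
\end{equation}
We define the \emph{entropy defect} by
$$ \cN(x,s)=\frac m2\log\frac{2\pi e}{\beta(s)-\Lambda}-S(x,s). $$
It is invariant under parabolic scaling, and tends to $0$ as $s\to0$ by the short
time asymptotics of $p_s$. We have $\partial_s\cN=m\beta-\mathcal J$, so $\cN$ is
nonnegative and nondecreasing in $s$. Moreover
\begin{equation}\label{eq:boxN}
 \Box\cN=\tr(\beta g-I).
\end{equation}

Let $u$ be smooth with compact support, and $u_s=P_su$. The function
$e(s)=P_{\sigma-s}|\nabla u_s|^2(y)$ satisfies
$e'=2\Lambda e-2P_{\sigma-s}|\nabla^2u_s|^2(y)$, and the variance of $u$ for
$\nu_{y,\sigma}$ equals $2\int_0^\sigma e$. Therefore
\begin{equation}\label{eq:var}
 \Var_{\nu_{y,\sigma}}(u)-\frac{|\nabla u_\sigma|^2(y)}{\beta(\sigma)}
 =\int_0^\sigma\frac2{\beta(s)}P_{\sigma-s}|\nabla^2u_s|^2(y)\,ds .
\end{equation}
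As $\nabla u_\sigma(y)=\int u\,\xi\,d\nu_{y,\sigma}$, duality gives
$0\leq I\leq\beta g$.

\subsection{Entropy controls curvature}
Up to sign, $\cN$ is the pointed Nash entropy of the Ricci flow generated by $g$.
With constants depending on the dimension, the next result is a case of the
$\eps$-regularity theorems of Hein-Naber \cite{HN} and Bamler \cite{Bam}. We need
absolute constants, so we give a proof. The identity \eqref{eq:boxN} and the bound
$I\leq\beta g$ are in \cite{Bam}. The components of $\xi$ are also used as almost
linear functions by Chow and Koirala \cite{CK}.

\begin{prop}\label{prop:eps}
There is an absolute constant $\eps_0>0$ such that, if $t$ satisfies \eqref{eq:t}
and $\cN(\cdot,1)\leq\eps_0$ on $\{t>0\}$, then $|\Rm|\leq100$ on $\{t\geq1\}$.
\end{prop}
\begin{proof}
Suppose that $Q=|\Rm|(x)>100$ and $t(x)\geq1$. If some point of
$\{t>t(x)-4Q^{-1/2}\}$ has $|\Rm|>4Q$, replace $x$ by this point, and repeat. The
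process stops because the curvature is bounded, and it lowers $t$ by less than
$8/10$. Multiply the metric by the final value of $Q$ and $t$ by $\sqrt Q$, then
subtract a constant from $t$. We obtain
$$ t(x)=0,\quad|\Rm|(x)=1,\quad|\Rm|\leq4\text{ on }\{t>-4\},\quad
 \cN(x,1)\leq\eps_0 . $$
In particular $\Lambda\leq1$. By \eqref{eq:comm} and Lemma~\ref{lem:bern},
$|\nabla\Rm|\leq C$ on $\{t\geq-3\}$. We claim that
\begin{equation}\label{eq:key}
 \tr(\beta g-I)(y,\sigma)\geq c\,\sigma|\Rm|^2(y)\qquad
 \text{if }t(y)\geq-2\text{ and }\sigma\leq1 .
\end{equation}

For $u$ with compact support, apply Lemma~\ref{lem:bern} to
$\Theta_s=\nabla^2u_s$ on the interval $[\sigma/2,\sigma]$. It shows that the right
side of \eqref{eq:var} is at least $c\sigma^3|\nabla^3u_\sigma|^2(y)$. By the Ricci
identity,
$$ \Var_{\nu_{y,\sigma}}(u)-\beta^{-1}|\nabla u_\sigma|^2(y)\geq
 c\sigma^3|\Rm(\cdot,\cdot)\nabla u_\sigma|^2(y). $$
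Both sides are continuous in $u\in L^2(\nu_{y,\sigma})$. Let $(e_a)$ be an
orthonormal basis of eigenvectors of $I$, with eigenvalues $I_a\in[0,\beta]$, and
take $u=\langle\xi,e_a\rangle$. Its variance is $I_a$ and
$\nabla u_\sigma(y)=I_ae_a$, so
$$ \beta-I_a\geq I_a-I_a^2/\beta\geq c\sigma^3I_a^2|\Rm(\cdot,\cdot)e_a|^2 . $$
If every $I_a$ is at least $\beta/2\geq1/4\sigma$, summing over $a$ gives
\eqref{eq:key}. Otherwise $\tr(\beta g-I)\geq1/4\sigma$, and \eqref{eq:key} follows
from $|\Rm|(y)\leq4$.

The function $G=\zeta(t+2)^2|\Rm|^2$ satisfies $G(x)=1$ and $\Delta G\geq-C$. Thus
$P_sG(x)\geq1/2$ for $s\leq\sigma_0$, where $\sigma_0\leq1$ is absolute. From
\eqref{eq:boxN}, \eqref{eq:key} and $\cN\geq0$ we deduce
$$ \eps_0\geq\cN(x,\sigma_0)\geq
 \int_{\sigma_0/2}^{\sigma_0}c\,s\,P_{\sigma_0-s}G(x)\,ds\geq c\,\sigma_0^2/8 . $$
This is false if $\eps_0$ is small enough.
\end{proof}

\section{Approximate isometries}\label{sec:approx}

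\subsection{The setting}\label{sec:setting}
Let $(M,g_0)$ and $(X,g)$ be complete connected $m$-manifolds of bounded geometry,
both Einstein with constant $-\Lambda<0$. We make three hypotheses.
\begin{enumerate}
\item[(H1)] On $M$ one has $|\sec|\leq K$ and $\inj\geq1/K$.
\item[(H2)] There is a smooth proper function $b:M\to[0,\infty)$ with
$|\nabla b|\leq1$, $\Delta b\geq m/K$ and $|\nabla^2b|\leq Km$.
\item[(H3)] A closed domain $E\subset X$ with compact boundary is identified, by a
diffeomorphism, with the complement of a bounded open subset of $M$. On $E$ one has
$|\nabla^k(g-g_0)|=O(\exp(-m^{7/8}b))$ for every $k\geq0$.
\end{enumerate}
From now on $c$ and $C$ depend only on $K$, and $m$ is large in terms of $K$.

Until the end of Section~\ref{sec:iter}, \emph{we multiply both metrics by
$m^{7/4}$ and $b$ by $m^{7/8}$}, keeping the same notation. Put
$$ \iota=\frac{m^{7/8}}{100K},\qquad D=\frac{m^{1/8}}{101K}. $$
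On $M$ we now have
\begin{equation}\label{eq:scaled}
\begin{gathered}
 \inj\geq100\iota,\qquad|\sec|\leq(100\iota)^{-2},\qquad\Lambda\leq Cm^{-3/4},\\
 |\nabla b|\leq1,\qquad\Delta b\geq101D,\qquad|\nabla^2b|\leq m .
\end{gathered}
\end{equation}
Let $R_0$ be the curvature tensor of $M$. Each of the $m^3$ vectors
$R_0(e_i,e_j)e_k$ has length at most $Cm^{-7/4}$. Using Lemma~\ref{lem:bern} at the
curvature scale, with $t$ constant, we get
\begin{equation}\label{eq:R0}
 |R_0|\leq Cm^{-1/4},\qquad|\nabla R_0|\leq C\sup|R_0|^{3/2}\leq Cm^{-3/8}.
\end{equation}
The letter $\eps$ will denote any quantity bounded by $Ce^{-cD}$. It absorbs all
fixed powers of $m$.

\subsection{Definition}
The \emph{defect} of a map $\varphi$ from a domain of $X$ to $M$ is the function
$$ Z(\varphi)=|\varphi^*g_0-g|+|\nabla d\varphi|^2 . $$
An \emph{approximate isometry of level $T\in\RR$} consists of an open set
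$V\subset X$ and a smooth map $\varphi$ from a neighborhood of $\overline V$ to
$M$, such that:
\begin{enumerate}
\item[(i)] $V$ and $E$ differ by a bounded set, the covariant derivatives of
$d\varphi$ are bounded, and $d(\varphi(x),x)\to0$ at infinity in $E$;
\item[(ii)] the function $F=b\circ\varphi-T$ is positive on $V$ and zero on
$\partial V$;
\item[(iii)] $Z(\varphi)\leq e^{-D-F}$ on $V$.
\end{enumerate}
The map $\varphi$ is not required to be injective. By (H3), the identity of
$\{b>T\}$ is an approximate isometry for large $T$.

We fix an approximate isometry $(V,\varphi)$, extend $F$ by zero to $X$, and set
$$ V_j=\{F\geq jD\},\qquad F_s=P_sF,\qquad t=F_1 . $$

\subsection{The drift}
\begin{lemma}\label{lem:drift}
For $0<s\leq\sqrt m$, the function $F_s$ is $4$-Lipschitz, subharmonic, and
nondecreasing in $s$. Moreover:
\begin{enumerate}
\item if $d(x,V_1)\leq Ds$, then $\nu_{x,s}(F\leq1)\leq\eps$;
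\item if $t(x)\geq3D$, then $\nu_{x,1}$ gives mass $1-\eps$ to
$\{F>2D+1\}\cap B(x,3\sqrt m)$, and in particular $d(x,V_2)\leq3\sqrt m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau=\tr\nabla d\varphi$ be the tension field. For a function $f$ on $M$,
\begin{equation}\label{eq:chain}
 \Delta(f\circ\varphi)=\tr\nabla^2f(d\varphi,d\varphi)+df(\tau).
\end{equation}
By (iii) and \eqref{eq:scaled}, $|\nabla F|\leq2$ and $\Delta F\geq100D$ on $V$. By
(ii), $F$ is then $2$-Lipschitz on $X$, and $\Delta F\geq100D\,1_V$ as a
distribution. So $F_s$ is $4$-Lipschitz by \eqref{eq:BE}, and
$$ \Delta F_s(y)=\partial_sF_s(y)\geq100D\,\nu_{y,s}(V)\geq0 . $$
Let $y\in V_1$. As long as $F_s(y)\geq D+50Ds$, \eqref{eq:conc} gives
$\nu_{y,s}(V)\geq3/4$. This lower bound on $F_s(y)$ holds for small $s$, hence for
all $s\leq\sqrt m$. If $d(x,V_1)\leq Ds$, it follows that $F_s(x)\geq D+46Ds$, and
\eqref{eq:conc} gives (1). For (2), apply \eqref{eq:conc} to $F$ and to
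$d(x,\cdot)$.
\end{proof}

\subsection{A Lipschitz extension}
We do not know yet that $\varphi$ extends continuously to $X$. We extend it to a
large neighborhood of $V$ by a Whitney type construction, using centers of mass
\cite{Kar} of heat kernels.

\begin{lemma}\label{lem:ext}
There is a smooth map $\tilde\varphi:\{d(\cdot,V_1)<30\sqrt m\}\to M$ such that
$\tilde\varphi=\varphi$ on $V_2$ and $\|d\tilde\varphi\|\leq C$.
\end{lemma}
\begin{proof}
Fix a smooth nondecreasing function $q$, with $q(a)=a^2/2$ on $[0,3]$ and $q$
constant on $[4,\infty)$. For $z,z'\in M$ put $f_z(z')=\iota^2q(d(z,z')/\iota)$.
This function is comparable to $\min(d(z,z'),\iota)^2$, and
$|\nabla f_z|^2\leq Cf_z$. By Jacobi field comparison, its Hessian on $M\times M$
has operator norm at most $C$. Its Hessian in $z$ is at least $\frac34g_0$ when
$d(z,z')\leq3\iota$.

Call $(x,s)$ \emph{admissible} if $0\leq s\leq\sqrt m$ and $d(x,V_1)\leq Ds$. Set
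$$ \mu_{x,s}=\varphi_*\big(\zeta(F)\nu_{x,s}\big),\qquad
 f^s(x)=\int f\,d\mu_{x,s}=P_s\big(\zeta(F)\,f\circ\varphi\big)(x). $$
The first two derivatives of $\zeta(F)$ are polynomially bounded in $m$ and
supported in $\{F\leq1\}$. At admissible points, Lemma~\ref{lem:drift},
\eqref{eq:BE} and \eqref{eq:chain} therefore show that $\mu_{x,s}$ has mass
$1-\eps$, and that
\begin{equation}\label{eq:fs}
 |\nabla f^s|\leq4\int|\nabla f|\,d\mu_{x,s}+\eps\sup|f|,\qquad
 |\partial_sf_z^s|\leq Cm .
\end{equation}

\emph{The center of mass.} Let $(x,s)$ be admissible with $s\geq1$. Let $y\in V_1$
be a point nearest to $x$, and $o=\varphi(y)$. By \eqref{eq:fs} we have
$f_o^s(y)\leq Cms$, and $(1+f_o^s)^{1/2}$ is $C$-Lipschitz along the segment from
$y$ to $x$. Since $D^2s\leq m$, we obtain
$$ f_o^s(x)\leq Cms\leq Cm^{-1/4}\iota^2 . $$
Hence $\mu_{x,s}$ has mass $1-O(m^{-1/4})$ in $B(o,\iota/20)$. The function
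$z\mapsto f_z^s(x)$ then has Hessian at least $\frac12g_0$ on $B(o,\iota)$, and is
at least $c\iota^2$ outside $B(o,\iota/10)$. It has a unique minimum point
$z_s(x)$. This point lies in $B(o,\iota/10)$, and the minimum is at most $Cms$.
Differentiate in $x$ the equation $\nabla_zf_z^s(x)=0$, and apply \eqref{eq:fs} to
the derivative of $f_z$ in a unit direction at $z$. We get $\|dz_s\|\leq C$. We also
put $z_0=\varphi$ on $V_1$.

\emph{Change of scale.} For all $z,z',p\in M$ we have
$$ \big|f_p(z')-f_p(z)+\langle\nabla f_p(z),\nabla_zf_z(z')\rangle\big|
 \leq Cf_z(z'). $$
Indeed this is Taylor's formula if $d(z,z')\leq3\iota$, and otherwise the left side
is $O(\iota^2)$. Taking $z=z_s(x)$ and integrating in $z'$ against $\mu_{x,s}$
gives $|f_p^s(x)-f_p(z_s(x))|\leq Cms$. If $2s\leq\sqrt m$, we deduce from
\eqref{eq:fs} that
$$ |f_p(z_{2s}(x))-f_p(z_s(x))|\leq Cms . $$
Choose $p$ on the geodesic from $z_{2s}(x)$ through $z_s(x)$, at distance $\iota$
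beyond $z_s(x)$. This yields
$$ d(z_s(x),z_{2s}(x))\leq Cms/\iota\leq CDs . $$
In the same way $d(z_0,z_1)\leq CD$ on $V_1$.

\emph{Interpolation.} Take $\varphi$ on $\{F\geq\frac32D\}$. Interpolate along
geodesics from $z_0$ to $z_1$ as $F$ decreases from $\frac32D$ to $D$. Take $z_1$
where $0<d(\cdot,V_1)\leq D/2$. For $j\geq0$, interpolate from $z_{2^j}$ to
$z_{2^{j+1}}$ as $d(\cdot,V_1)$ increases from $2^{j-1}D$ to $2^jD$. We reach the
distance $31\sqrt m$ with admissible pairs only. In each zone the distance between
the two maps is at most $C$ times the width, so the result is locally
$C$-Lipschitz. It remains to smooth it on a compact set disjoint from $V_2$.
\end{proof}

\subsection{Estimates}
The next proposition controls $X$ at points where $\varphi$ is not defined.

\begin{prop}\label{prop:curv}
One has $\cN(\cdot,1)\leq Cm^{-1/4}$ on $\{t\geq3D\}$. Consequently the curvature
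of $X$ satisfies $|\Rm|\leq100$ on $\{t\geq4D\}$.
\end{prop}
\begin{proof}
The second assertion follows from the first and Proposition~\ref{prop:eps}, applied
to $(t-3D)/4$.

Let $t(x)\geq3D$. Write $\nu=\nu_{x,1}=e^{-f}\vol$, $\beta=\beta(1)\in[\frac12,1]$
and $\theta=m^{-1/2}$. The cutoff
$$ \omega=\zeta(F-2D)\,\zeta\big(4\sqrt m-d(x,\cdot)\big) $$
is $C$-Lipschitz, has compact support in $V_2$, and satisfies
$\nu(\omega\neq1)\leq\eps$. By Lemma~\ref{lem:ext}, $\varphi(\supp\omega)$ lies in a
ball of radius $C\sqrt m\ll\iota$. Let $o$ be the center of mass of
$\varphi_*(\omega\nu)$, and put
$$ u=\exp_o^{-1}\circ\,\varphi,\qquad\psi=\tfrac12|u|^2 . $$
Then $\int\omega u\,d\nu=0$, and $|u|\leq C\sqrt m$ on $\supp\omega$.

Along a unit geodesic from $o$, the differential of $\exp_o$ at distance $r$ is
$1+a(r)$ in a parallel frame. If $R(\rho)$ is the Jacobi operator, of trace
$-\Lambda$, the Jacobi equation gives
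$$ a(r)=-\frac1r\int_0^r(r-\rho)\rho R(\rho)\,d\rho+O(r^4/\iota^4) $$
in operator norm, with the same error for $ra'(r)$. Thus
$\|a\|=O(r^2/\iota^2)$ and $\tr a=\Lambda r^2/6+O(mr^4/\iota^4)$. For
$r\leq C\sqrt m$ we have $mr^4/\iota^4\leq C\theta$. Using (iii), we obtain on
$\supp\omega$
\begin{equation}\label{eq:normal}
\begin{aligned}
 |\nabla u|^2&=m-\tfrac\Lambda3|u|^2+O(\theta),&
 \Delta\psi&=m+\tfrac\Lambda3|u|^2+O(\theta),\\
 |\nabla\psi|^2&=|u|^2+O(\theta),&
 \vol&=e^{\Lambda|u|^2/6+O(\theta)}\,u^*\vol_{\RR^m}.
\end{aligned}
\end{equation}

Let $q=\int\omega^2|u|^2d\nu$. The Poincar\'e inequality \eqref{eq:BE} for
$\omega u$ gives $(\beta-\Lambda)q\leq m-\Lambda q/3+C\theta$, that is,
$$ (\beta-\tfrac23\Lambda)q-m\leq C\theta . $$
On the other hand, \eqref{eq:fisher}, \eqref{eq:normal} and an integration by parts
give
\begin{align*}
 \int\omega^2|\nabla f-\beta\nabla\psi|^2d\nu
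 &\leq m\beta-2\beta(m+\tfrac13\Lambda q)+\beta^2q+C\theta\\
 &=\beta\big((\beta-\tfrac23\Lambda)q-m\big)+C\theta .
\end{align*}
The left side is nonnegative. We conclude that
\begin{equation}\label{eq:two}
 \int\omega^2|\nabla f-\beta\nabla\psi|^2d\nu\leq C\theta,\qquad
 \frac{\beta q}2\geq\frac m2+\frac{m\Lambda}{3\beta}-C\theta .
\end{equation}

Let $\gamma$ be the Gaussian probability measure on $\RR^m$ with density
$N^{-1}e^{-(\beta-\Lambda/3)|v|^2/2}$, where $N=(2\pi/(\beta-\Lambda/3))^{m/2}$. By
\eqref{eq:normal}, the measure $\gamma_X=N^{-1}e^{-\beta\psi}\vol$ equals
$e^{O(\theta)}u^*\gamma$ on $\supp\omega$. Define $G\geq0$ by
$G^2\gamma_X=\omega^2\nu$. The first half of \eqref{eq:two} says that
$\int|\nabla G|^2d\gamma_X\leq C\theta$.

The map $u$ is a local diffeomorphism near $\supp\omega$, with $\|du^{-1}\|\leq2$.
So $\bar G(v)=(\sum_{u(y)=v}G(y)^2)^{1/2}$ is a compactly supported Lipschitz
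function on $\RR^m$, with
$$ \int\bar G^2d\gamma=1+O(\theta),\qquad\int|\nabla\bar G|^2d\gamma\leq C\theta . $$
Gross's logarithmic Sobolev inequality \cite{Gro}, whose constant is independent of
$m$, bounds the entropy of $\bar G^2$ relative to $\gamma$ by $C\theta$. Pinsker's
inequality then gives $\int|\bar G^2-1|\,d\gamma\leq C\sqrt\theta$. Since
$a\log_+a\leq a\log a+|a-1|$ for $a\geq0$, and $G\leq\bar G\circ u$, we find
$$ \int\omega^2\log G^2\,d\nu\leq2\int\bar G^2\log_+\bar G^2\,d\gamma
 \leq C\sqrt\theta . $$
Now $\log G^2=\log\omega^2+\log N+\beta\psi-f$. Therefore
$$ \int\omega^2f\,d\nu\geq\log N+\frac{\beta q}2-C\sqrt\theta . $$

We have no pointwise bound on $f$ outside $\supp\omega$. However
$\Var_\nu(f)\leq Cm$ by \eqref{eq:BE} and \eqref{eq:fisher}, so that
$\int\omega^2f\,d\nu=S\int\omega^2d\nu+O(\eps)$. With \eqref{eq:two}, this gives
$$ S\geq\log N+\frac m2+\frac{m\Lambda}{3\beta}-C\sqrt\theta . $$
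Finally $m\Lambda^2\leq C\theta$, whence
$$ \cN(x,1)\leq\frac m2\log\frac{\beta-\Lambda/3}{\beta-\Lambda}
 -\frac{m\Lambda}{3\beta}+C\sqrt\theta\leq C\sqrt\theta .$$
\end{proof}

\section{Propagation}\label{sec:prop}
We now deform $\tilde\varphi$ by the harmonic map flow of Eells and Sampson
\cite{ES}. The result will be an approximate isometry of lower level.

\subsection{The flow}
Choose a smooth function $\chi\leq1$ on $X$ with $|\nabla\chi|\leq m^{-1/2}$,
equal to $1$ where $d(\cdot,V_1)\leq10\sqrt m$, negative where
$d(\cdot,V_1)\geq20\sqrt m$, and having $0$ as a regular value. On
$\Omega=\{\chi>0\}$ consider the equation
\begin{equation}\label{eq:flow}
 \partial_s\varphi_s=\chi^2\tau(\varphi_s),\qquad\varphi_0=\tilde\varphi .
\end{equation}
We write $A=d\varphi_s$ and $A_i=Ae_i$, for an orthonormal frame $(e_i)$ of $X$.
The Weitzenb\"ock formula reads
\begin{equation}\label{eq:weitz}
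 \nabla_i\tau=(\Delta A)_i+\Lambda A_i+\sum_kR_0(A_i,A_k)A_k .
\end{equation}

\begin{lemma}\label{lem:flow}
The flow \eqref{eq:flow} exists for $0\leq s\leq1$, and $\|A\|\leq C$.
\end{lemma}
\begin{proof}
As $\partial\Omega$ is compact, the metric $\chi^{-2}g$ on $\Omega$ is complete,
with bounded geometry. Equation \eqref{eq:flow} is the harmonic map flow of this
metric, plus a drift term whose coefficients are bounded with all their
derivatives. By standard parabolic theory it has a solution with bounded
derivatives for a short time. The solution persists as long as $\chi\ell$ is
bounded, where $\ell=\|A\|$.

At a point where $\ell>0$, let $v$ be a unit vector with $|Av|=\ell$. Put
$e=Av/\ell$ and $a=\partial_v\chi/\chi$. Extend $v$ to a unit vector field such
that, at this point,
$$ \nabla_iv=a(e_i-\langle e_i,v\rangle v),\qquad\Delta v=-(m-1)a^2v . $$
The function $|Av|$ touches $\ell$ from below. At the point we have
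$\partial_v|Av|=\langle(\nabla_vA)v,e\rangle$, so
$$ \Delta|Av|\geq\langle(\Delta A)v,e\rangle+2a\langle\tau,e\rangle
 -2a\,\partial_v|Av|-ma^2\ell . $$
Moreover
$\partial_s|Av|=\chi^2\langle\nabla_v\tau,e\rangle+2a\chi^2\langle\tau,e\rangle$.
The terms $\langle\tau,e\rangle$ cancel in the difference. By \eqref{eq:weitz} and
\eqref{eq:scaled} we get, in the barrier sense,
$$ \partial_s\ell\leq\chi^2\Delta\ell+2\chi|\nabla\chi||\nabla\ell|
 +\big(2+Cm^{-3/4}\chi^2\ell^2\big)\ell . $$
While $\chi\ell$ is bounded, this is a linear inequality with bounded coefficients
for the metric $\chi^{-2}g$, and $\ell$ grows at most exponentially in this metric.
By the maximum principle $\ell$ is bounded, and $\sup\ell$ is dominated by the
solution of $U'=2U+Cm^{-3/4}U^3$ with $U(0)=C$. For large $m$, this solution is at
most $e^3U(0)$ on $[0,1]$.
\end{proof}

\subsection{Decay of the defect}
Put $h=\varphi_s^*g_0-g$ and $B=|\nabla A|^2$, so that the defect is $Z=|h|+B$. By
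Lemma~\ref{lem:flow}, $|h|\leq C\sqrt m$. By Lemma~\ref{lem:drift}, $\chi=1$ near
$\{t\geq3D\}$. Recall also that $F\leq F_s\leq t$ for $s\leq1$.

\begin{lemma}\label{lem:boch}
On $\{t\geq3D\}$ one has $\Box|A|^2\leq-2B+Cm$ and $\Box|h|\leq2B+C|h|$, the latter
weakly. On $\{t\geq4D\}$ one has
$$ \Box B\leq-2|\nabla^2A|^2+CB+|h| . $$
\end{lemma}
\begin{proof}
Let $p=AA^*-1$. It has the same eigenvalues as $h=A^*A-1$, so $|p|=|h|$. Write
$R_0(p)v=\sum p_{ab}R_0(v,e_a)e_b$ in an orthonormal frame of $M$. Because the two
Einstein constants agree, \eqref{eq:weitz} becomes
$$ \Box A=R_0(p)A . $$
We have $|R_0(p)|\leq|R_0||h|$. Diagonalizing $p$, we also have
$\|R_0(p)\|\leq Cm^{-3/4}$. The first two inequalities now follow from
$$ \Box h_{ij}=\langle\Box A_i,A_j\rangle+\langle A_i,\Box A_j\rangle
 -2\sum_k\langle\nabla_kA_i,\nabla_kA_j\rangle . $$

For the third, Leibniz's rule and the bounds above give
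$$ |\nabla\Box A|\leq C|\nabla R_0||h|+C\sqrt B . $$
The commutator $[\Box,\nabla]A$ is computed from the curvature of
$T^*X\otimes\varphi_s^*TM$ and its divergence. It contains three kinds of terms.
\begin{itemize}
\item Terms linear in $\nabla A$, with coefficient $\Lambda$, $\Rm$, or $R_0$
composed with $A$ in two arguments. They are bounded by $C\sqrt B$, by
Proposition~\ref{prop:curv} and \eqref{eq:R0}.
\item The term $R_0(\partial_s\varphi_s-\tau,A_j)A_i$, which is zero.
\item The divergence of $\Rm$, which is zero, and
$\sum_k(\nabla_{A_k}R_0)(A_k,A_j)A_i$. Here $\sum_kA_k\otimes A_k=1+p$ and $R_0$ is
divergence free, so this term is bounded by $C|\nabla R_0||h|$.
\end{itemize}
Hence $|\Box\nabla A|\leq C\sqrt B+Cm^{-3/8}|h|$. We conclude by observing that
$m^{-3/4}|h|^2\leq Cm^{-1/4}|h|$.
\end{proof}

\begin{lemma}\label{lem:decay}
For $0\leq s\leq1$ one has
\begin{align}
 Z&\leq e^{6D-F_s}&&\text{on }\{F_s\geq5D\},\label{eq:Z}\\
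 b\circ\varphi_s-T&\leq F_s-100Ds+D&&\text{on }\{F_s\geq8D\}.\label{eq:b}
\end{align}
\end{lemma}
\begin{proof}
We begin with rough bounds. Since $\Box F_s=0$, the cutoffs
$\omega=\zeta(F_s-4D)$ and $\tilde\omega=\zeta(F_s-3D)$ have gradient and heat
operator bounded by $C$. Lemma~\ref{lem:boch} gives
$$ \Box(\omega^2B)\leq C\tilde\omega^2B+C\sqrt m,\qquad
 \Box(\tilde\omega^2|A|^2)\leq-\tilde\omega^2B+Cm . $$
For a suitable constant $C_1$, the function $G=\omega^2B+C_1\tilde\omega^2|A|^2$
thus satisfies $\Box G\leq Cm$. At $s=0$ it is supported in $V_2$, where
$\varphi_0=\varphi$, so $G_0\leq Cm$. It follows that $Z\leq Cm$ on
$\{F_s\geq5D\}$.

Repeat this argument with $t$ in place of $F_s$ in the cutoffs, for which
$\Box\omega\leq C$ and $\Box\tilde\omega\leq C$ still hold, and with $s\omega^2B$ in
place of $\omega^2B$. It gives $B\leq Cm/s$ on $\{t\geq5D\}$. As
$|\tau|\leq\sqrt{mB}$, we get
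\begin{equation}\label{eq:move}
 d(\varphi_s,\tilde\varphi)\leq Cm\qquad\text{on }\{t\geq5D\}.
\end{equation}

On the space-time region $\{F_s\geq5D\}$, Lemma~\ref{lem:boch} gives
$\Box Z\leq C_2Z$. The barrier
$$ W=m^2\exp\big((C_2+16)s+5D-F_s\big) $$
satisfies $\Box W=(C_2+16-|\nabla F_s|^2)W\geq C_2W$. It exceeds $Z$ where
$F_s=5D$, by the rough bound, and at $s=0$, by (iii). The maximum principle gives
$Z\leq W$. This implies \eqref{eq:Z}, because $e^D$ is larger than $Cm^2$.

Next consider $y=b\circ\varphi_s-T-F_s+100Ds$ on $\{F_s\geq7D\}$. There
$|h|\leq e^{-D}$ by \eqref{eq:Z}, so
$$ \Box y=100D-\tr\nabla^2b(A,A)\leq100D-101D+me^{-D}\leq0 . $$
We have $y=0$ at $s=0$. Every point $x$ of the region is within $3\sqrt m$ of
$V_2$, so Lemma~\ref{lem:ext} gives $b(\tilde\varphi(x))-T\leq F(x)+C\sqrt m$. With
\eqref{eq:move}, this shows that $y\leq Cm$. We may therefore compare $y$ with the
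supersolution $m^2\exp(16s+7D-F_s)$, which is less than $D$ on $\{F_s\geq8D\}$.
This proves \eqref{eq:b}.
\end{proof}

\subsection{The iteration}\label{sec:iter}
\begin{prop}\label{prop:step}
If $(V,\varphi)$ is an approximate isometry of level $T$, there is an approximate
isometry $(V',\varphi')$ of level $T-D$ such that
\begin{equation}\label{eq:disp}
 d(\varphi',\varphi)\leq\sqrt m\,e^{3D-F/2}\qquad\text{on }\{F>8D\}.
\end{equation}
\end{prop}
\begin{proof}
Put $\varphi'=\varphi_1$, $F'=b\circ\varphi'-T+D$ and
$$ V'=\{t>8D\}\cap\{F'>0\}. $$
By \eqref{eq:b}, $F'\leq t-98D$ on $\{t\geq8D\}$. In particular $F'<0$ where
$t=8D$. So $F'$ vanishes on the whole of $\partial V'$, which is (ii). On $V'$,
\eqref{eq:Z} gives
$$ Z(\varphi')\leq e^{6D-t}\leq e^{-92D-F'}, $$
which implies (iii). The bound \eqref{eq:disp} follows from \eqref{eq:Z} and
$|\tau|\leq\sqrt{mZ}$. Since $b$ is proper, it shows that $d(\varphi'(x),x)\to0$ at
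infinity in $E$, and that $E\setminus V'$ is bounded. Finally $V'\setminus E$ is
bounded by Lemma~\ref{lem:drift}, and the derivatives of $\varphi'$ are bounded by
parabolic regularity. This is (i).
\end{proof}

We can now prove the general form of Theorem~\ref{theo:main}.

\begin{theo}\label{theo:tech}
Let $(M,g_0)$ and $(X,g)$ be as in Section~\ref{sec:setting}, and satisfy
\textup{(H1)}, \textup{(H2)} and \textup{(H3)}. If $m$ is large in terms of $K$,
there is an isometry $\varphi:X\to M$ such that $d(\varphi(x),x)\to0$ at infinity in
$E$.
\end{theo}
\begin{proof}
Start from the identity of $\{b>T\}$ and apply Proposition~\ref{prop:step}
repeatedly. We get approximate isometries $(V^j,\varphi^j)$ of levels $T-jD$. Since
$b\geq0$, condition (ii) forces $\partial V^j$ to be empty as soon as $T-jD<0$. As
$X$ is connected, we then have $V^j=X$, and $X\setminus E$ is bounded.

For such $j$, the function $F$ is at least $jD-T$ everywhere. By \eqref{eq:disp}
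the maps $\varphi^j$ converge uniformly, and by (iii) their defects tend uniformly
to $0$. They converge therefore in $C^1$ on compact sets to a local isometry
$\varphi$, with $d(\varphi(x),x)\to0$ at infinity. Since $X$ is complete, $\varphi$
is a covering. The fiber over $z$ has diameter tending to $0$ as $z\to\infty$, while
distinct points of a fiber are at distance at least $2\inj M$. So the covering has
one sheet.
\end{proof}

\subsection{Asymptotically symmetric metrics}
We return to the original scale. Let $(M,g_0)$ be as in Theorem~\ref{theo:main}.
Denote by $H$ the volume growth exponent of the model space. The pair $(\Lambda,H)$
equals $(m-1,m-1)$, $(m+2,m)$ or $(m+8,m+2)$, in the real, complex and quaternionic
cases. Put $C^{k,\alpha}_\delta=w^\delta C^{k,\alpha}$. Let
$L=\nabla^*\nabla-2\mathring R$ be the linearized Einstein operator on symmetric
$2$-tensors. The metric is \emph{unobstructed} if $L$ has no $L^2$ kernel. We use
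the following results of \cite[Sections I.3 and I.4]{Biq00}.

\begin{theo}[\cite{Biq00}]\label{theo:biq}
\begin{enumerate}
\item For $0<\delta<H$, the operator $L:C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$
is Fredholm of index $0$, and its kernel is its $L^2$ kernel. The same holds for
$\Delta+a(H-a)$ on functions, when $0<a<\delta<H-a$.
\item Let $\delta>0$ be small, and let $g'$ be a smooth metric close enough to $g_0$
in $C^{k,\alpha}_\delta$, with $k$ large. There is a diffeomorphism $\Psi$, moving
points by $O(w^\delta)$, such that $\kappa=\Psi^*g'-g_0$ belongs to
$C^{2,\alpha}_\delta$ and satisfies the Bianchi gauge condition
$\operatorname{div}\kappa=\frac12d\tr\kappa$.
\end{enumerate}
\end{theo}

\begin{lemma}\label{lem:b}
The manifold $M$ satisfies \textup{(H2)} with $K$ replaced by a constant depending
only on $K$, for a function $b$ such that $b+\log w$ is bounded above.
\end{lemma}
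\begin{proof}
Let $\lambda=m^2/2K$. Since $\lambda<\lambda_0\leq H^2/4$, we can write
$\lambda=a(H-a)$ with $0<a<H/2$. We have $(\Delta+\lambda)w^a=O(w^{a+\delta})$ for
some $\delta>0$. By Theorem~\ref{theo:biq}, there is a solution of
$\Delta v=-\lambda v$ with $v-w^a\in C^{2,\alpha}_{a+\delta}$. It is positive near
infinity. It is positive everywhere, since a nonzero negative part would have
Rayleigh quotient $\lambda<\lambda_0$.

We have $\Delta\log v=-\lambda-|\nabla\log v|^2$, and $|\nabla\log v|\to a$ at
infinity. At an interior maximum of $|\nabla\log v|$, Bochner's formula gives
$$ \Lambda|\nabla\log v|^2\geq|\nabla^2\log v|^2\geq|\nabla\log v|^4/m . $$
Thus $|\nabla\log v|\leq2m$ on $M$. Define $b=-(\log v)/2m$, plus a constant making
it nonnegative. It is proper, $b+\log w$ is bounded above, $|\nabla b|\leq1$ and
$\Delta b\geq m/4K$.

For the Hessian, apply Lemma~\ref{lem:bern} in the metric $m^2g_0$, with $t=mb$ and
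$\Theta=dv$. In this metric $|\Rm|$ and the eigenvalue are at most $1$, and
$|dv|\leq2v\leq2e^2v(y)$ on $\{t>t(y)-1\}$. Back in the metric $g_0$, we obtain
$|\nabla^2v|\leq Cm^2v$. Hence $|\nabla^2b|\leq Cm$.
\end{proof}

\begin{lemma}\label{lem:contact}
The metric $g_0$ is unobstructed. If $g$ is an Einstein metric near infinity with
the same conformal infinity, then after a diffeomorphism inducing the identity at
infinity, $g-g_0=O(w^{m/2})$ with all derivatives.
\end{lemma}
\begin{proof}
By Kato's inequality and the bound $|R_0|\leq Cm^{3/2}$, we have
$L\geq m^2/K-Cm^{3/2}>0$ on $L^2$. So $g_0$ is unobstructed, and $L$ is invertible
for all weights $0<\delta<H$.

Put $g'=g_0+\zeta(-\log w-R)(g-g_0)$. For small $\delta$ this metric tends to $g_0$
in $C^{k,\alpha}_\delta$ as $R\to\infty$. Fix $R$ large, and let $\kappa$ be given by
Theorem~\ref{theo:biq}. Outside a compact set, $g_0+\kappa$ is Einstein and in
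Bianchi gauge. There $\kappa$ solves an elliptic equation $L\kappa=Q(\kappa)$, where
$Q$ is at least quadratic in $(\kappa,\nabla\kappa,\nabla^2\kappa)$. If
$\kappa\in C^{2,\alpha}_{\delta'}$, then $L\kappa\in C^{0,\alpha}_{2\delta'}$, so
$\kappa\in C^{2,\alpha}_{\min(2\delta',m/2)}$. After finitely many steps
$\kappa\in C^{2,\alpha}_{m/2}$. Elliptic regularity gives the higher derivatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main} and Corollary~\ref{cor:rigid}]
Asymptotically symmetric manifolds have bounded geometry. Hypothesis (H1) is part of
\eqref{eq:tame}, and (H2) is Lemma~\ref{lem:b}. Let $E$ be a collar of the
components of the boundary of $X$ which form the conformal infinity of $M$. For
large $m$ we have $w^{m/2}=O(\exp(-m^{7/8}b))$, so Lemma~\ref{lem:contact} gives
(H3). Theorem~\ref{theo:tech} then applies. The corollary is the case $K=4$.
\end{proof}

\subsection{Wormholes}
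It remains to prove Proposition~\ref{prop:worm}. The manifold $M$ is unobstructed by
Lemma~\ref{lem:contact}, so the gluing theorem of \cite[Section 4]{BR} applies. We
recall what it provides as the gluing parameters tend to $0$.

The metric of $M$ is first made complex hyperbolic near the points of surgery, by a
perturbation tending to $0$ uniformly in $C^2$. Half-balls around these points are
then removed, and the adjacent annuli are identified in pairs. Each annulus is
isometric to a region $\{|\rho|<R\}$ of $\CH^n$, where $\rho$ is a difference of two
Busemann functions and $R\to\infty$. Finally, the metric is made Einstein by a second
perturbation, which also tends to $0$ uniformly in $C^2$.

Thus $M^\sharp$ is covered by the annuli and by the complement of their middle walls
$\{\rho=0\}$. Up to an error $o(1)$ in $C^2$, each of these open sets is isometric to
an open set of $\CH^n$ or of $M$. The function $\rho$ is $2$-Lipschitz, so every unit
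ball of $M^\sharp$ lies in one of them. This gives $|\sec|\leq2K$ and
$\inj\geq1/2K$ for small parameters.

Using functions of $\rho/R$, choose cutoffs $\omega_i$ subordinate to this cover, with
$\sum\omega_i^2=1$ and $\sum|\nabla\omega_i|^2=O(R^{-2})$. For $f$ with compact
support,
$$ \int|\nabla f|^2=\sum_i\int|\nabla(\omega_if)|^2-\sum_i\int|\nabla\omega_i|^2f^2
 \geq\Big(\frac{m^2}K-o(1)\Big)\int f^2, $$
because $M$ and $\CH^n$ are both $K$-tame. Hence $M^\sharp$ is $2K$-tame for small
parameters, and Theorem~\ref{theo:main} applies to it. \qed

\end{document}
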